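\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.4cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\eps}{\varepsilon}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Hi}{\mathcal{H}}
\newcommand{\Ki}{\mathcal{K}}
\newcommand{\Uf}{\mathfrak{U}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Tt}{\widetilde{T}}
\newcommand{\defe}{\operatorname{def}}
\newcommand{\dist}{\operatorname{dist}}

\title{Ulam stability of lamplighters and Thompson groups\\ beyond finite dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

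\begin{document}
\maketitle

\begin{abstract}
We prove that Thompson's groups $F,F',T$ and $V$ are uniformly stable on an infinite-dimensional Hilbert space for every unitarily invariant norm that is not equivalent to the operator norm. This range of norms is optimal. In tracial von Neumann algebras, $F,F',V$ and the lamplighters over infinite amenable groups are flexibly stable for all unitarily invariant norms, whereas $T$ is not. For an arbitrary infinite group $\Lambda$, the lamplighter $\Gamma\wr\Lambda$ is stable if and only if $\Lambda$ is. These results extend theorems of Fournier-Facio and Rangarajan, which concern submultiplicative norms in finite dimension and amenable $\Lambda$. They also confirm a conjecture of those authors on Hilbert--Schmidt approximations.
\end{abstract}

\section{Introduction}

Let $G$ be a countable group, and let $M$ be a von Neumann algebra with a unitarily invariant norm $\|\cdot\|$, which may take the value $\infty$. For maps $\phi,\psi:G\to M$ put
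\[
\defe(\phi):=\sup_{g,h\in G}\|\phi(gh)-\phi(g)\phi(h)\|,\qquad
\dist(\phi,\psi):=\sup_{g\in G}\|\phi(g)-\psi(g)\|.
\]
Given a family $\Uf$ of normed unitary groups $\U(M)$, the group $G$ is \emph{uniformly $\Uf$-stable} if the distance from a map $\phi:G\to\U(M)\in\Uf$ to the homomorphisms $G\to\U(M)$ tends to $0$ with $\defe(\phi)$, uniformly over $\Uf$. Stability holds \emph{with a linear estimate} if this distance is $O(\defe(\phi))$.

For norms such as the normalized Hilbert--Schmidt norm, one also has to allow a small change of dimension. Write $M_\infty:=M\bar\otimes B(\ell^2)$, and identify $M$ with the corner $eM_\infty e$, where $e:=1\otimes e_{11}$. The norm extends to $M_\infty$ (Section~\ref{ss:norms}).

\begin{definition}
A \emph{$\delta$-correction} of $\phi:G\to\U(M)$ consists of a projection $P\in M_\infty$, a partial isometry $U\in PM_\infty e$ and a representation $\rho:G\to\U(PM_\infty P)$ such that
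\[
\|e-U^*U\|\le\delta,\qquad \|P-UU^*\|\le\delta,\qquad \dist(\phi,U^*\rho(\cdot)U)\le\delta .
\]
\end{definition}

Kazhdan proved that amenable groups are stable for the operator norm on all Hilbert spaces \cite{Kaz}. Following work of Gowers and Hatami on finite groups \cite{GH}, De Chiffre, Ozawa and Thom showed that for amenable $G$ every $\phi$ has an $O(\defe(\phi))$-correction, whatever the algebra and the norm \cite{DOT}. For non-amenable groups, the positive results on unitary targets that we know of are finite-dimensional. They include certain higher rank lattices \cite{BOT,GLMR}, and the two theorems of Fournier-Facio and Rangarajan from which we start \cite[Theorems 1.2 and 1.3]{FFR}. These say that Thompson's groups $F,F',T,V$, and the lamplighters $\Gamma\wr\Lambda$ with $\Lambda$ infinite and amenable, are uniformly stable with a linear estimate for submultiplicative norms on matrix algebras. Their method does not reach infinite dimensions \cite[Remark 6.1]{FFR}. Moreover, two recent preprints show that $F$ is not amenable \cite{OA1}, and that operator norm stability on all Hilbert spaces characterizes amenability \cite{OA2}.

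Our first result is that, for Thompson's groups, the operator norm is the only exception. Note that every unitarily invariant norm on $B(\Hi)$ becomes submultiplicative after rescaling.

\begin{theorem}[Sections \ref{s:thompson} and \ref{s:sharp}]\label{thm:BH}
There are absolute constants $\eps_0,C>0$ with the following property. Let $G\in\{F,F',T,V\}$, and let $\|\cdot\|$ be a submultiplicative unitarily invariant norm on $B(\Hi)$.
\begin{enumerate}
\item Suppose that $\dim\Hi<\infty$, or that $\|\cdot\|$ is not equivalent to the operator norm. Then every $\phi:G\to\U(\Hi)$ with $\defe(\phi)\le\eps_0$ is within $C\defe(\phi)$ of a unitary representation on $\Hi$.
\item In the remaining case, $G$ is not uniformly stable.
\end{enumerate}
\end{theorem}

Item 1 includes the Schatten $p$-norms on $\ell^2$ for $1\le p<\infty$. Item 2 is a consequence of \cite{BOT,OA1,OA2}, and it is the only place where we use \cite{OA1,OA2}.

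Next we drop submultiplicativity. Let $\tau$ be a faithful normal semifinite trace on $M$. We call the norm \emph{admissible} if
\[
\sup\{\tau(p): p\in M\text{ a projection},\ \|p\|\le R\}<\infty\qquad\text{for every }R.
\]
When $\tau$ is finite every norm is admissible, including the operator norm. The $L^p$-norms with $p<\infty$ are always admissible.

\begin{theorem}[Sections \ref{s:lamplighters}--\ref{s:sharp}]\label{thm:tracial}
Let $G$ be $F$, $F'$, $V$, or $\Gamma\wr\Lambda$ with $\Lambda$ infinite and amenable. For every admissible norm, every $\phi:G\to\U(M)$ has a $300\defe(\phi)$-correction.

In contrast, $T$ has maps into $\mathrm{II}_1$ factors with arbitrarily small operator norm defect, which have no $\delta$-correction with $\delta<1$ in any $L^p$-norm, $1\le p\le\infty$.
\end{theorem}

We know of no earlier example of a non-amenable group satisfying the conclusion of \cite{DOT} in all tracial von Neumann algebras.

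For lamplighters, amenability of $\Lambda$ can be removed altogether. For a $\Lambda$-set $X$ write $\Gamma\wr_X\Lambda:=(\bigoplus_X\Gamma)\rtimes\Lambda$.

\begin{theorem}[Section \ref{s:lamplighters}]\label{thm:lamp}
Let $\Gamma$ and $\Lambda$ be any groups, and suppose that all orbits of $\Lambda$ on $X$ are infinite. Fix an admissible norm, a map $\phi:\Gamma\wr_X\Lambda\to\U(M)$ and $\delta\ge\defe(\phi)$. If $\phi|_\Lambda$ has a $\delta$-correction, then $\phi$ has a $169\delta$-correction.

In particular, let $\Uf$ be any family of normed unitary groups as in Theorem~\ref{thm:BH}(1). Then $\Gamma\wr_X\Lambda$ is uniformly $\Uf$-stable (with a linear estimate) if and only if $\Lambda$ is.
\end{theorem}

This is new already for the operator norm on matrices. For instance, it applies to $\Gamma\wr T$ and $\Gamma\wr V$. In finite dimension, Thompson's groups need no change of dimension for any norm, and for the simple ones we find the optimal linear estimate.

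\begin{theorem}[Section \ref{s:approx}]\label{thm:fd}
Let $G\in\{F,F',T,V\}$, and let $\phi:G\to U(n)$ have defect $\eps$ for some unitarily invariant norm. Then $\phi$ is within $600\eps$ of a representation $G\to U(n)$, which is trivial if $G\ne F$ and factors through $F/F'$ if $G=F$.

If $G\neq F$ and the norm is submultiplicative, then $\dist(\phi,1)\le\eps+600^2\eps^2$. The coefficient $1$ of $\eps$ is optimal.
\end{theorem}

Hence none of the four groups is uniformly approximable in the normalized Hilbert--Schmidt norm (Corollary~\ref{cor:approx}), as conjectured in \cite[Section 7]{FFR}. We have not tried to optimize the other constants.

The proofs use no cohomology. Say that $N\le G$ has \emph{commuting conjugates in $G$} if for every finitely generated $H\le N$ and every $n$ there are $t_1,\dots,t_n\in G$ such that the groups $t_iHt_i^{-1}$ pairwise commute. The key result is the following.

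\begin{theorem}[Section \ref{s:lamplighters}]\label{thm:core}
Suppose that $N$ has commuting conjugates in $G$. For every admissible norm and every $\phi:G\to\U(M)$, the restriction $\phi|_N$ is within $3\defe(\phi)$ of a contractive positive definite map $N\to M$.
\end{theorem}

Several ideas come from earlier work. The passage from positive definite maps to representations, by dilating and taking a spectral projection, is that of \cite{DOT}; we replace amenability in it by weak almost periodicity. The product measure in the proof of Theorem~\ref{thm:core} is modelled on Monod's computation of the bounded cohomology of lamplighters \cite{Mon}, which also underlies \cite{FFR}. Here Bessel's inequality takes the place of ergodicity. Commuting conjugates were used for quasimorphisms and bounded cohomology in \cite{Kot,FFL,CFFLM}. Our use of highly transitive actions for $V$ and $T$ is a nonlinear counterpart of computations in \cite{MN,And}. These parallels suggest a question, which we leave open.

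\begin{question}
Suppose that $H^2_b(G;E)=0$ for all separable dual modules $E$. Does $G$ satisfy the first conclusion of Theorem~\ref{thm:tracial}, with some constant, for the $L^2$-norm?
\end{question}

\noindent\textbf{Conventions:} Groups and sets acted upon are countable. Hilbert spaces and preduals are separable. The operator norm is denoted by $\|\cdot\|_\infty$, and ``bounded'' refers to it. Limits and closed convex hulls of operators are ultraweak.

\medskip
\noindent\textbf{Outline:} Section~\ref{s:preli} reduces stability to approximation by positive definite maps. Section~\ref{s:her} extends such approximations from subgroups. We treat lamplighters in Section~\ref{s:lamplighters} and Thompson's groups in Section~\ref{s:thompson}. Section~\ref{s:sharp} contains the negative results, and Section~\ref{s:approx} the finite-dimensional ones.

\section{Uniform stability and positive definite maps}\label{s:preli}

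\subsection{Norms and tight sets}\label{ss:norms}

As in \cite{DOT}, unitarily invariant norms are ultraweakly lower semicontinuous by definition. A norm on $M$ extends to $M_\infty$ by $\|x\|:=\sup\|axb\|$, where $a\in eM_\infty$ and $b\in M_\infty e$ range over contractions. Any other unitarily invariant extension may be used instead. We also write $\tau$ for $\tau\otimes\operatorname{Tr}$. By \cite[Section 2]{DOT},
\[
\|axb\|\le\|a\|_\infty\|x\|\|b\|_\infty,\quad \|x^*\|=\|x\|,\quad \|x^*x\|=\|xx^*\|,\quad 0\le x\le y\Rightarrow\|x\|\le\|y\|,
\]
\begin{equation}\label{eq:CS}
\|x^*y\|\le\tfrac12\big(\|x^*x\|+\|y^*y\|\big).
\end{equation}
Norm bounds pass to closed convex hulls. In particular they pass to means of bounded operator-valued functions, which are defined by duality with the predual.

\begin{remark}\label{rem:BH}
Let $M=B(\Hi)$. A norm is submultiplicative exactly when rank-one projections have norm at least $1$, that is, when it dominates $\|\cdot\|_\infty$. In this case a $\delta$-correction with $\delta<1$ has $U^*U=e$ and $UU^*=P$, so $U^*\rho(\cdot)U$ is a representation on $\Hi$.

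If a norm on $B(\Hi)$ is not admissible, then $\dim\Hi=\infty$ and all finite rank projections have norm at most some $R$. By semicontinuity $\|e\|\le R$, so the norm is equivalent to $\|\cdot\|_\infty$. Thus the norms in Theorem~\ref{thm:BH}(1) are admissible.
\end{remark}

Until the end of Section~\ref{s:thompson}, the norm is admissible.

\begin{definition}
A bounded set $S\subset M_\infty$ is \emph{tight} if for every $\eta>0$ there is $R$ such that each $x\in S$ can be written as $a+b$ with $\|a\|_2\le R$ and $\|b\|_\infty\le\eta$.
\end{definition}

Here $\|a\|_2=\tau(a^*a)^{1/2}$. Tightness is preserved by sums, adjoints and multiplication by bounded sets. It is also preserved by closed convex hulls, because the sets $\{a:\|a\|_2\le R,\ \|a\|_\infty\le R'\}$ are ultraweakly compact. For two families of operators we write $x_s\equiv y_s$ if the differences $x_s-y_s$ form a tight set.

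\begin{lemma}\label{lem:tight}
A bounded set $S\subset M_\infty e$ with $\sup_{x\in S}\|x^*x\|<\infty$ is tight. In particular this applies if $\sup_{x\in S}\|x\|<\infty$.
\end{lemma}

\begin{proof}
The projection $p:=\chi_{(\eta^2,\infty)}(x^*x)$ lies in $M$ and satisfies $\eta^2\|p\|\le\|x^*x\|$. So $\tau(p)$ is bounded independently of $x\in S$. Write $x=xp+x(1-p)$.
\end{proof}

A \emph{test functional} is one of the form $\omega=\tau(\,\cdot\,d)$, where $d\in M_\infty$ has support of finite trace. Test functionals are continuous for both $\|\cdot\|_2$ and $\|\cdot\|_\infty$. They are dense in the predual, so they detect ultraweak convergence of bounded nets.

\subsection{Averages and limits}

A \emph{unitary action} of a group $N$ on $M_\infty$ is an action $n\cdot x=\sigma(n)x\sigma'(n)^*$, where $\sigma,\sigma':N\to\U(M_\infty)$ are representations. A representation in a corner is extended by the identity on the complement.

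\begin{lemma}\label{lem:mean}
Every group $N$ has a mean $m$ on $\ell^\infty(N)$ with the following property. Given a unitary action and $x\in M_\infty$ such that $\{n\cdot x-x:n\in N\}$ is tight, the element $m_n(n\cdot x)$ is fixed by $N$. Moreover it equals $m_n(\alpha(n)\cdot x)$ for every $\alpha\in\operatorname{Aut}(N)$.
\end{lemma}

\begin{proof}
By the Ryll-Nardzewski theorem, the weakly almost periodic functions on $N$ carry a unique invariant mean \cite[Section 3.1]{Gre}. By uniqueness it is $\operatorname{Aut}(N)$-invariant. Let $m$ be any mean on $\ell^\infty(N)$ extending it. It suffices to show that $f(n):=\omega(n\cdot x)$ is weakly almost periodic for each test functional $\omega$. We have
\[
f(nk)=f(n)+\omega\big(n\cdot(k\cdot x-x)\big).
\]
The linear map $a\mapsto(\omega(n\cdot a))_n\in\ell^\infty(N)$ is bounded both on $L^2(\tau)$ and on $M_\infty$, and balls in $L^2(\tau)$ are weakly compact. By tightness, for every $\eta>0$ the right translates of $f$ lie within $\eta$ of a weakly compact set. A set with this property is relatively weakly compact, by Grothendieck's lemma \cite[Chapter XIII, Lemma 2]{Die}.
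\end{proof}

\begin{lemma}\label{lem:limit}
Let $N$ act unitarily on $M_\infty$. Let $N$ also act on an infinite linearly ordered set $Z$, so that any two strictly increasing tuples of the same length lie in one orbit. If $z\mapsto\xi_z\in M_\infty$ is equivariant and $\{\xi_z-\xi_{z'}:z,z'\in Z\}$ is tight, then $\xi_z$ converges along the cofinite filter of $Z$.
\end{lemma}

\begin{proof}
Fix $\eta>0$ and $z_0\in Z$. Write $\xi_z-\xi_{z_0}=a_z+b_z$ with $\|a_z\|_2\le R$ and $\|b_z\|_\infty\le\eta$. By the Banach--Saks theorem there is a strictly monotone sequence $(z_j)_{j\ge1}$ along which the Ces\`aro means of $a_{z_j}$ converge in $L^2(\tau)$. So for some large $k$, the sets $A=\{z_1,\dots,z_k\}$ and $B=\{z_{k+1},\dots,z_{2k}\}$ satisfy
\begin{equation}\label{eq:blocks}
\frac1k\sum_{z\in A}\xi_z-\frac1k\sum_{z\in B}\xi_z=a+b,\qquad \|a\|_2\le\eta,\quad\|b\|_\infty\le2\eta .
\end{equation}
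By transitivity, such a decomposition exists for all $k$-element sets $A,B$ with $A<B$ or $B<A$.

Suppose that $\omega(\xi_z)$ has two distinct cluster values, for some test functional $\omega$. Then there are two infinite subsets of $Z$ on which it stays close to the first and to the second value, respectively. Any two disjoint sets of size $2k$ contain $k$-element subsets $A,B$ as above, one in each. For small $\eta$ this contradicts \eqref{eq:blocks}.
\end{proof}

\subsection{From positive definite maps to representations}

Until the end of Section~\ref{s:thompson}, $\phi:G\to\U(M)$ is a map with $\defe(\phi)\le\eps<\infty$. Put $\Phi(x,y):=\phi(x^{-1}y)$. This kernel is left invariant, and
\begin{equation}\label{eq:Phi}
\|\Phi(x,w)\Phi(w,y)-\Phi(x,y)\|\le\eps,\qquad
\|\Phi(x,w)\Phi(y,w)^*-\Phi(x,y)\|\le\eps .
\end{equation}
A kernel $K$ is \emph{positive definite} if all finite matrices $[K(x_i,x_j)]$ are positive. Positive definite maps $\psi:G\to M$ correspond to invariant positive definite kernels, by $K(x,y)=\psi(x^{-1}y)$.

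\begin{definition}
Let $\eps\le\delta<\infty$. We say that $\phi$ is \emph{$\delta$-positive on} $N\le G$ if there is a contractive positive definite map $\psi:N\to M$ with $\dist(\phi|_N,\psi)\le\delta$.
\end{definition}

Since $\|\phi(1)-e\|\le\eps$, we may increase $\psi(1)$ and assume that $\psi(1)=e$. Kasparov's form of Stinespring's theorem \cite[Section 2]{DOT} then gives a representation $\pi:N\to\U(M_\infty)$ and $W\in M_\infty e$ with
\begin{equation}\label{eq:dil}
W^*W=e,\qquad \psi(g)=W^*\pi(g)W .
\end{equation}
A $\delta$-correction with $\delta\ge\eps$ witnesses $\delta$-positivity. Here is the converse.

\begin{proposition}\label{prop:cut}
If $\phi$ is $\delta$-positive on $G$, then it has a $13\delta$-correction with $\tau(P)\le2\tau(e)$.
\end{proposition}

\begin{proof}
Take $\pi,W$ as in \eqref{eq:dil}. Put $q:=WW^*$, $q_g:=\pi(g)q\pi(g)^*$ and $x_g:=(1-q)\pi(g)W$. The elements
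\[
x_g^*x_g=e-\psi(g)^*\psi(g),\qquad W^*(1-q_g)W=e-\psi(g)\psi(g)^*
\]
have norm at most $2\delta$, and hence so does $(1-q)q_g(1-q)=x_gx_g^*$. By Lemma~\ref{lem:tight}, $\{x_g\}$ is tight. Therefore so is the set of differences
\[
q_g-q=(1-q)q_g-q(1-q_g)=x_gW^*\pi(g)^*-Wx_{g^{-1}}^*\pi(g)^* .
\]
By Lemma~\ref{lem:mean}, the positive contraction $B:=m_g(q_g)$ commutes with $\pi$. Let $P:=\chi_{[1/2,1]}(B)$, so that $P\le2B$ and $1-P\le2(1-B)$. In particular $\tau(P)\le2\tau(e)$. For $X:=PW$ we obtain
\begin{align*}
\|e-X^*X\|&=\|W^*(1-P)W\|\le4\delta,\\
\|P-XX^*\|&=\|P(1-q)P\|=\|(1-q)P(1-q)\|\le4\delta .
\end{align*}
Let $\rho:=P\pi$. By \eqref{eq:CS},
\[
\|\psi(g)-X^*\rho(g)X\|=\|W^*(1-P)\pi(g)(1-P)W\|\le4\delta .
\]
Finally let $X=U|X|$ be the polar decomposition. Then $0\le e-U^*U\le e-X^*X$ and $0\le P-UU^*\le P-XX^*$. Also $0\le U^*U-|X|\le e-X^*X$, so $\|U-X\|\le4\delta$. Altogether $\dist(\phi,U^*\rho(\cdot)U)\le\delta+4\delta+8\delta$.
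\end{proof}

\section{Hereditary properties}\label{s:her}

In this section $\phi$ is $\delta$-positive on a subgroup $N\le G$, and $Y:=G/N$. We give three conditions under which positivity extends to $G$. All three use the following form of induction.

\begin{lemma}\label{lem:induce}
There are elements $c(g,y)\in\U(M_\infty)$ with $c(gh,y)=c(g,hy)c(h,y)$, and elements $v_y(x)\in M_\infty e$ with $v_y(x)^*v_y(x)=e$, for $g,h,x\in G$ and $y\in Y$, such that:
\begin{enumerate}
\item $v_{gy}(gx)=c(g,y)v_y(x)$;
\item $K_y(x,x'):=v_y(x)^*v_y(x')$ is within $\delta+2\eps$ of $\Phi(x,x')$;
\item $v_y(x)\equiv v_y(1)\phi(x)$, as $x$ and $y$ vary.
\end{enumerate}
If $\delta$-positivity is witnessed by a representation $N\to\U(M)$, then $c$ and $v$ can be taken with values in $\U(M)$.
\end{lemma}

\begin{proof}
Take $\pi,W$ as in \eqref{eq:dil}; in the last case take $\pi=\psi$ and $W=e$. Choose representatives $s_y\in y$ and put
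\[
c(g,y):=\pi(s_{gy}^{-1}gs_y),\qquad v_y(x):=c(x,x^{-1}y)\,W\,\phi(s_{x^{-1}y})^* .
\]
Item 1 follows from the cocycle identity. With $s=s_{x^{-1}y}$ and $s'=s_{x'^{-1}y}$ we have
\[
K_y(x,x')=\phi(s)\,\psi(s^{-1}x^{-1}x's')\,\phi(s')^*,
\]
which gives Item 2. Finally $r:=v_y(x)-v_y(1)\phi(x)$ satisfies $r^*r=2e-2\operatorname{Re}(\phi(x)^*K_y(1,x))$. This has norm at most $2(\delta+2\eps)$, so Lemma~\ref{lem:tight} gives Item 3.
\end{proof}

Call a kernel $L:Y\times Y\to M_\infty$ \emph{equivariant} if $L(gy,gy')=c(g,y)L(y,y')c(g,y')^*$. If $L$ is equivariant, contractive and positive definite, then
\begin{equation}\label{eq:pull}
K(x,x'):=v_{xN}(x)^*\,L(xN,x'N)\,v_{x'N}(x')
\end{equation}
is an invariant, contractive, positive definite kernel on $G$ with values in $M$.

\subsection{Coamenable subgroups and semidirect products}

The first statement is the analogue of \cite[Proposition 1.5]{FFR}.

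\begin{proposition}\label{prop:coam}
If $N$ is coamenable in $G$, then $\phi$ is $(\delta+2\eps)$-positive on $G$.
\end{proposition}

\begin{proof}
The kernels $K_y$ are positive definite, and $K_{gy}(gx,gx')=K_y(x,x')$. Average them over a $G$-invariant mean on $Y$.
\end{proof}

\begin{proposition}\label{prop:semi}
If $G=N\rtimes\Lambda$ and $\phi$ is $\delta'$-positive on $\Lambda$, then $\phi$ is $(2\delta+\delta'+6\eps)$-positive on $G$.
\end{proposition}

\begin{proof}
Let $\psi'$ witness positivity on $\Lambda$. Identify $Y$ with $\Lambda$, and note that $N$ acts trivially on $Y$. For $n\in N$ consider the positive definite kernel
\[
X_n(\lambda,\lambda'):=v_\lambda(n\lambda)\,\psi'(\lambda^{-1}\lambda')\,v_{\lambda'}(n\lambda')^*
=c(n,\lambda)X_1(\lambda,\lambda')c(n,\lambda')^* .
\]
The element $\phi(n\lambda)\psi'(\lambda^{-1}\lambda')\phi(n\lambda')^*$ is within $\delta'+\eps$ of $e$. So Lemmas~\ref{lem:tight} and \ref{lem:induce}(3) give $X_n(\lambda,\lambda')\equiv v_\lambda(1)v_{\lambda'}(1)^*$. Put $L:=m_n(X_n)$, where $m$ is the mean on $N$ from Lemma~\ref{lem:mean}. Then $L$ is positive definite and $N$-equivariant. For $\kappa\in\Lambda$ we have
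\[
c(\kappa,\lambda)X_n(\lambda,\lambda')c(\kappa,\lambda')^*=X_{\kappa n\kappa^{-1}}(\kappa\lambda,\kappa\lambda'),
\]
so the last assertion of Lemma~\ref{lem:mean} shows that $L$ is $\Lambda$-equivariant too.

Define $K$ by \eqref{eq:pull}. For $x\in\lambda N$ and $x'\in\lambda'N$, the value $K(x,x')$ is a mean of the products
\[
K_\lambda(x,n\lambda)\,\psi'(\lambda^{-1}\lambda')\,K_{\lambda'}(n\lambda',x').
\]
Each is within $2(\delta+2\eps)+\delta'$ of $\Phi(x,n\lambda)\Phi(n\lambda,n\lambda')\Phi(n\lambda',x')$, which is within $2\eps$ of $\Phi(x,x')$.
\end{proof}

\subsection{Highly transitive actions}

Without an invariant mean on $Y$, we can still attach a kernel to each point of $Y$, and then let that point go to infinity.

\begin{lemma}\label{lem:xi}
There are contractive positive definite kernels $\xi_z:Y\times Y\to M_\infty$, for $z\in Y$, such that:
\begin{enumerate}
\item $\xi_{gz}(gy,gy')=c(g,y)\xi_z(y,y')c(g,y')^*$;
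\item $\xi_z(y,y')\equiv v_y(1)v_{y'}(1)^*$;
\item $\|v_y(x)^*\xi_z(y,y')v_{y'}(x')-\Phi(x,x')\|\le3\delta+8\eps$ for all $x,x'\in G$ and $y,y',z\in Y$.
\end{enumerate}
They take values in $M$ if $c$ and $v$ do.
\end{lemma}

\begin{proof}
Let $C(y,z)$ be the closed convex hull of $\{v_y(a)v_z(a)^*:a\in G\}$. Then
\[
C(gy,gz)=c(g,y)C(y,z)c(g,z)^* .
\]
By Lemma~\ref{lem:induce}(3), the elements of $C(y,z)$ are $\equiv v_y(1)v_z(1)^*$, as $y$ and $z$ vary. So Lemma~\ref{lem:mean} provides a point of $C(y,z)$ fixed by the stabilizer of $(y,z)$. Choose such a point for one pair in each $G$-orbit, and translate it. This gives an equivariant kernel $D$ with $D(y,z)\in C(y,z)$. Put
\[
\xi_z(y,y'):=D(y,z)D(y',z)^* .
\]
Items 1 and 2 follow. The element $v_y(x)^*\xi_z(y,y')v_{y'}(x')$ lies in the closed convex hull of the products $K_y(x,a)K_z(a,a')K_{y'}(a',x')$. Each of these is within $3(\delta+2\eps)+2\eps$ of $\Phi(x,x')$.
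\end{proof}

\begin{proposition}\label{prop:ht}
If $Y$ is infinite and $G$ acts $k$-transitively on it for all $k$, then $\phi$ is $(3\delta+8\eps)$-positive on $G$.
\end{proposition}

\begin{proof}
Fix $y,y'\in Y$. Apply Lemma~\ref{lem:limit} to the stabilizer of $(y,y')$ acting on $Y\setminus\{y,y'\}$, with any linear order. It shows that $L(y,y'):=\lim_z\xi_z(y,y')$ exists. The kernel $L$ is positive definite, and it is equivariant because $G$ preserves the cofinite filter. Conclude by \eqref{eq:pull} and Lemma~\ref{lem:xi}(3).
\end{proof}

\section{Commuting conjugates and lamplighters}\label{s:lamplighters}

The idea behind Theorem~\ref{thm:core} is to hide $H$ as one coordinate among many independent random ones. A function that is bounded in $L^2$ depends very little on a typical coordinate, and this substitutes for the invariance of a mean.

\begin{proof}[Proof of Theorem~\ref{thm:core}]
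It suffices to show that $\phi$ is $3\eps$-positive on each finitely generated $H\le N$. Indeed, we can then extend the approximants by zero and take a pointwise limit along an exhaustion of $N$. Fix a probability measure $\mu$ on $H$ with full support.

\emph{Step 1: a family of kernels.} Fix $n$, and choose $t_1,\dots,t_n$ such that the groups $t_iHt_i^{-1}$ pairwise commute. Then
\[
\theta:H^n\to G,\qquad \theta(w):=\prod_{i=1}^n t_iw_it_i^{-1},
\]
is a homomorphism. Let $a,b,w\in H^n$ be independent with law $\mu^n$. For $x,y,z\in H$ define
\begin{align*}
A_i(x,w)&:=\E_a\big[\Phi(t_ix,\theta a)\,\Phi(\theta a,\theta w)\ \big|\ a_i=x\big],\\
K_i^z(x,y)&:=\E_w\big[A_i(x,w)A_i(y,w)^*\ \big|\ w_i=z\big].
\end{align*}
Each $K_i^z$ is a contractive positive definite kernel on $H$. By \eqref{eq:Phi}, $A_i(x,w)$ is within $\eps$ of $\Phi(t_ix,\theta w)$. Since $\Phi(t_ix,t_iy)=\Phi(x,y)$, another application of \eqref{eq:Phi} gives
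\begin{equation}\label{eq:three}
\|K_i^z(x,y)-\Phi(x,y)\|\le3\eps .
\end{equation}
For $h\in H$, let $h^{(i)}\in H^n$ have entry $h$ at position $i$ and $1$ elsewhere. Multiplication by $h^{(i)}$ carries the law of $a$ given $a_i=x$ to its law given $a_i=hx$. Moreover $t_ihx=\theta(h^{(i)})t_ix$. By invariance of $\Phi$ we get $A_i(hx,h^{(i)}w)=A_i(x,w)$, and therefore
\begin{equation}\label{eq:equiv}
K_i^{hz}(hx,hy)=K_i^z(x,y).
\end{equation}

\emph{Step 2: the dependence on $z$ is small.} Put $u_i(a):=\Phi(t_ia_i,\theta a)\in\U(M)$ and
\[
f_{a,b}(w):=\Phi(\theta a,\theta w)\Phi(\theta b,\theta w)^*-\Phi(\theta a,\theta b).
\]
Expanding the definitions, $K_i^z(x,y)-K_i^{z'}(x,y)$ equals
\begin{equation}\label{eq:diff}
\E_{a,b}\Big[u_i(a)\Big(\E_w[f_{a,b}\mid w_i=z]-\E_w[f_{a,b}\mid w_i=z']\Big)u_i(b)^*\ \Big|\ a_i=x,\ b_i=y\Big].
\end{equation}
All values $f_{a,b}(w)$ lie in $\{s\in M:\|s\|\le\eps,\ \|s\|_\infty\le2\}$, which is tight. So given $\eta>0$ there is $R$, \emph{independent of $n$}, such that $f_{a,b}=f'_{a,b}+f''_{a,b}$ with $\|f'_{a,b}(w)\|_2\le R$ and $\|f''_{a,b}(w)\|_\infty\le\eta$. The contribution of $f''$ to \eqref{eq:diff} has operator norm at most $2\eta$.

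For $f'$, put $\Delta_i^z(a,b):=\E_w[f'_{a,b}\mid w_i=z]-\E_w[f'_{a,b}]$. The functions $w\mapsto\Delta_i^{w_i}(a,b)$ are the projections of $f'_{a,b}$ to $n$ pairwise orthogonal subspaces of $L^2(\mu^n;L^2(\tau))$. Bessel's inequality gives $\sum_i\mu(z)\|\Delta_i^z(a,b)\|_2^2\le R^2$, whence
\[
\frac1n\sum_{i=1}^n\|\Delta_i^z(a,b)\|_2\le\frac{R}{\sqrt{n\mu(z)}}\qquad\text{for all }a,b,z.
\]
The conditional law of $(a,b)$ in \eqref{eq:diff} is at most $(\mu(x)\mu(y))^{-1}$ times its unconditional law. So the contribution of $f'$ to \eqref{eq:diff}, averaged over $i$, has $2$-norm at most
\[
\frac{R}{\mu(x)\mu(y)\sqrt n}\Big(\mu(z)^{-1/2}+\mu(z')^{-1/2}\Big).
\]

\emph{Step 3: the limit.} Let $K^{z,n}:=\frac1n\sum_iK_i^z$. Apply a test functional, let $n\to\infty$, and then let $\eta\to0$. Step 2 shows that $K^{z,n}(x,y)-K^{z',n}(x,y)\to0$. So the limit $K$ of $K^{z,n}$ along a free ultrafilter does not depend on $z$. It is contractive and positive definite. It is invariant by \eqref{eq:equiv}, and within $3\eps$ of $\Phi$ by \eqref{eq:three}.
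\end{proof}

Together with Propositions~\ref{prop:coam} and \ref{prop:cut}, this yields:

\begin{corollary}\label{cor:crit}
If a coamenable subgroup of $G$ has commuting conjugates in $G$, then $\phi$ is $5\eps$-positive on $G$, and has a $65\eps$-correction.
\end{corollary}

\begin{remark}
Suppose that every finitely generated subgroup of $G$ commutes with one of its conjugates. Then $G$ has commuting conjugates in itself: choose $t_{k+1}$ for the subgroup $\langle H,t_1,\dots,t_k\rangle$. So Corollary~\ref{cor:crit} covers the groups of \cite[Theorem 5.1]{FFR}. It also covers all groups with commuting cyclic conjugates \cite{CFFLM}, such as the stable braid and mapping class groups.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:lamp}, and of Theorem~\ref{thm:tracial} for lamplighters]
Let $G=\Gamma\wr_X\Lambda$ and $N=\bigoplus_X\Gamma$. A finitely generated subgroup of $N$ is supported on a finite set $A\subset X$. Since all orbits are infinite, for each finite $A'\subset X$ there is $\lambda\in\Lambda$ with $\lambda A\cap A'=\emptyset$ \cite[Lemma 2.3]{Neu}. Thus $A$ has infinitely many pairwise disjoint translates, and $N$ has commuting conjugates in $G$. If $\Lambda$ is amenable, Corollary~\ref{cor:crit} applies.

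In general, take $\eps=\defe(\phi)$. Then $\phi$ is $3\eps$-positive on $N$ and $\delta$-positive on $\Lambda$. By Proposition~\ref{prop:semi} it is $(\delta+12\eps)$-positive on $G$, so Proposition~\ref{prop:cut} gives a $169\delta$-correction. By Remark~\ref{rem:BH}, uniform $\Uf$-stability passes from $\Lambda$ to $G$, and so does a linear estimate. For the converse, pull a map back from $\Lambda$ to $G$, approximate it by a representation, and restrict to $\Lambda$.
\end{proof}

\section{Thompson groups}\label{s:thompson}

We use the standard actions of $F$ on $[0,1]$, of $T$ on $\R/\Z$ and of $V$ on $\{0,1\}^{\mathbb N}$; see \cite{CFP}. The group $F'$ consists of the elements of $F$ that are trivial near $0$ and $1$. It is simple, and it is transitive on increasing $k$-tuples of dyadic points of $(0,1)$. The group $T$ is transitive on positively oriented $k$-tuples of dyadic points of the circle, with point stabilizers isomorphic to $F$.

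\subsection{$F$, $F'$ and $V$}\label{ss:FV}

\begin{proof}[Proof of Theorems~\ref{thm:BH}(1) and \ref{thm:tracial} for $F$, $F'$ and $V$]
A finitely generated subgroup of $F'$ is supported in a compact subinterval of $(0,1)$, and $F'$ moves this interval to arbitrarily many disjoint ones. So $F'$ has commuting conjugates in itself, and we get a $39\eps$-correction for $F'$. Since $F/F'$ is abelian, we get a $65\eps$-correction for $F$.

Let $Y\subset\{0,1\}^{\mathbb N}$ be the set of eventually zero sequences, on which $V$ acts $k$-transitively for all $k$. Let $N$ be the stabilizer of $0^\infty$, and let $N_0\le N$ consist of the elements that are trivial near $0^\infty$. Near this point an element of $N$ replaces a prefix $0^a$ by $0^b$, so $N/N_0\cong\Z$. A finitely generated subgroup of $N_0$ is supported in a proper clopen set, which $V$ moves to arbitrarily many disjoint ones. Hence $\phi$ is $3\eps$-positive on $N_0$, and $5\eps$-positive on $N$. By Proposition~\ref{prop:ht} it is $23\eps$-positive on $V$, so it has a $299\eps$-correction.

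Theorem~\ref{thm:BH}(1) follows for these groups by Remark~\ref{rem:BH}.
\end{proof}

\subsection{$T$}

Let $\Tt$ be the group of all lifts of elements of $T$ to homeomorphisms of $\R$. It is a central extension of $T$ by the group generated by the unit translation $\zeta$. For dyadic $x$, let $\Tt(x)\cong F'$ be the subgroup of elements that are trivial near $x+\Z$.

\begin{lemma}\label{lem:map}
Every $g\in\Tt$ with $|g(0)|<1$ is a product of three elements of subgroups $\Tt(x)$. Every finite-dimensional unitary representation of $F'$, $V$ or $\Tt$ is trivial.
\end{lemma}

\begin{proof}
Choose a dyadic $x$ such that $0$ and $g(0)$ lie in one component of $\R\setminus(x+\Z)$, and choose $s\in\Tt(x)$ with $s(0)=g(0)$. Near $0$, the element $s^{-1}g$ agrees with some $f\in\Tt(1/2)$. Then $f^{-1}s^{-1}g\in\Tt(0)$.

We now argue as in \cite[Section 5.3]{FFR}. The groups $F'$ and $V$ are simple. Both contain a copy of $F$, which is finitely generated and not residually finite, hence not linear by Mal'cev's theorem. This settles $F'$ and $V$. By the first part, $\Tt$ is generated by copies of $F'$.
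\end{proof}

For $T$, the limit in Proposition~\ref{prop:ht} may depend on the arc in which $z$ goes to infinity. We will only be able to correct $\phi$ over arcs. The resulting monodromy is then killed by Lemma~\ref{lem:map}.

\begin{proof}[Proof of Theorem~\ref{thm:BH}(1) for $T$]
Here $M=B(\Hi)$, we write $1$ for its unit, and $\eps$ is small. The notation $O(\eps)$ refers to the norm $\|\cdot\|\ge\|\cdot\|_\infty$, with absolute constants. Let $Y=\Z[1/2]/\Z$, and let $N\cong F$ be the stabilizer of $0$.

By the case of $F$, the map $\phi|_N$ is within $O(\eps)$ of a representation on $\Hi$. So Lemmas~\ref{lem:induce} and \ref{lem:xi} apply with $c,v,\xi$ valued in $M$, and with $v_y(x)$ unitary. Replace $c(g,y)$ by $v_{gy}(1)^*c(g,y)v_y(1)=K_{gy}(1,g)$, and replace $\xi_z(y,y')$ by $v_y(1)^*\xi_z(y,y')v_{y'}(1)$. Then $c$ is still a unitary cocycle, the kernels $\xi_z$ are still contractive and positive definite, Lemma~\ref{lem:xi}(1) still holds, and
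\[
c(g,y)=\phi(g)+O(\eps),\qquad \xi_z(y,y')=1+O(\eps).
\]

\emph{Step 1: kernels on arcs.} By an \emph{arc} $J$ we mean the set of dyadic points in an open arc with distinct dyadic endpoints. For $y,y'\in J$ put
\[
L_J(y,y'):=\lim_{z\in Y\setminus J}\xi_z(y,y')=1+O(\eps).
\]
This limit exists by Lemma~\ref{lem:limit}, applied to the stabilizer of $(y,y')$ acting on the dyadic points in the component of $(\R/\Z)\setminus\{y,y'\}$ that contains $Y\setminus J$. The kernel $L_J$ is positive definite. If $J\subset J'$ then $L_{J'}$ restricts to $L_J$. Moreover $L_{gJ}(gy,gy')=c(g,y)L_J(y,y')c(g,y')^*$.

Let $W_y:\Hi\to\Ki_J$, for $y\in J$, be the minimal Kolmogorov decomposition of $L_J$. That is, $W_y^*W_{y'}=L_J(y,y')$ and the ranges of the $W_y$ span a dense subspace of $\Ki_J$. If $J\subset J'$, then $\Ki_J\subset\Ki_{J'}$ compatibly with the $W_y$. Each $g\in T$ induces a unitary
\[
\gamma_g:\Ki_J\to\Ki_{gJ},\qquad \gamma_gW_y=W_{gy}c(g,y),
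\]
and $\gamma_{gh}=\gamma_g\gamma_h$.

\emph{Step 2: making the kernels flat.} We have $(W_y-W_{y'})^*(W_y-W_{y'})=O(\eps)$. So $\|W_y-W_{y'}\|_\infty=O(\sqrt\eps)$, and these differences form a tight set once $\Ki_J$ is embedded in $\Hi\otimes\ell^2$. Lemma~\ref{lem:limit}, applied to the stabilizer of $J$, shows that
\[
B_J:=\lim_{z\in J}W_zW_z^*
\]
exists. It is a positive contraction on $\Ki_J$. We have $\gamma_gB_J\gamma_g^*=B_{gJ}$. For $J\subset J'$ we have $B_{J'}=B_J\oplus0$, since the limit defining $B_{J'}$ can be computed inside $J$.

Put $P_J:=\chi_{[1/2,1]}(B_J)$ and $X_y:=P_JW_y$. Then
\[
0\le W_y^*(1-P_J)W_y\le2W_y^*(1-B_J)W_y=2\lim_{z\in J}\big(L_J(y,y)-L_J(y,z)L_J(z,y)\big)=O(\eps).
\]
By \eqref{eq:CS}, it follows that $X_y^*X_{y'}=1+O(\eps)$. Also $\|B_J-W_yW_y^*\|_\infty=O(\sqrt\eps)$, so $X_yX_y^*\ge(\frac12-O(\sqrt\eps))P_J$. Thus for small $\eps$ the map $X_y:\Hi\to P_J\Ki_J$ is invertible, and $U_y:=X_y|X_y|^{-1}$ is unitary. Define
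\[
u_J(y,y'):=U_y^*U_{y'}=|X_y|^{-1}X_y^*X_{y'}|X_{y'}|^{-1}=1+O(\eps).
\]
These are unitaries with $u_J(y,y')u_J(y',y'')=u_J(y,y'')$. They inherit from $W_y$ and $B_J$ the compatibility with inclusions, and the identity $u_{gJ}(gy,gy')=c(g,y)u_J(y,y')c(g,y')^*$.

\emph{Step 3: monodromy.} For $y,y'\in\Z[1/2]\subset\R$, subdivide the segment from $y$ to $y'$ into dyadic segments of length less than $1$. Each piece projects into an arc $J$. Let $u(y,y')$ be the ordered product of the corresponding values of the $u_J$. By Step 2 this is independent of all choices, it satisfies $u(y,y')u(y',y'')=u(y,y'')$, and it is $\Tt$-equivariant. Therefore
\[
\rho(\tilde g):=u(0,\tilde g(0))\,c(g,0),\qquad\text{where $\tilde g\in\Tt$ lifts }g\in T,
\]
is a unitary representation of $\Tt$ on $\Hi$.

Now $\rho(\zeta)=u(0,\frac12)u(\frac12,1)=1+O(\eps)$, so $\rho(\zeta)-1$ is compact by Lemma~\ref{lem:tight}. If $\rho(\zeta)\ne1$, it has a finite-dimensional eigenspace with eigenvalue different from $1$. This space is $\Tt$-invariant because $\zeta$ is central, contradicting Lemma~\ref{lem:map}. So $\rho$ descends to $T$. Choosing the lift with $\tilde g(0)\in[0,1)$, we get $\rho(g)=\phi(g)+O(\eps)$.
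\end{proof}

\section{Sharpness}\label{s:sharp}

\begin{proof}[Proof of Theorem~\ref{thm:BH}(2)]
By \cite{OA2}, every countable non-amenable group has maps to the unitary group of a separable Hilbert space with arbitrarily small operator norm defect, and at distance more than $1/10$ from every representation. Adding a trivial summand is unnecessary, as the spaces constructed there are infinite-dimensional. The groups $T$ and $V$ contain non-abelian free subgroups, so for them instability already follows from \cite[Theorem 1.2]{BOT}. The group $F$ is non-amenable by \cite{OA1}, and hence so is $F'$.
\end{proof}

In a $\mathrm{II}_1$ factor the monodromy in Step 3 above can be non-trivial. The obstruction is the bounded Euler class.

\begin{proof}[Proof of Theorem~\ref{thm:tracial} for $T$]
Let $0<\beta<1$, and let $\sigma$ be the representation of $\Tt$ induced from the character $\zeta\mapsto\exp(2\pi i\beta)$ of $\langle\zeta\rangle$. Then $M:=\sigma(\Tt)''$ is a twisted group von Neumann algebra of $T$. It is a $\mathrm{II}_1$ factor, since non-trivial conjugacy classes of $T$ are infinite. Normalize $\tau(e)=1$.

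Let $s(g)$ be the lift of $g\in T$ that sends $0$ into $[0,1)$. Then $s(g)s(h)\in\{s(gh),s(gh)\zeta\}$. So $\phi:=\sigma\circ s$ has operator norm defect at most $2\pi\beta$.

Suppose that $(P,U,\rho)$ is a $\delta$-correction with $\delta<1$ for some $L^p$-norm. Then $\|\phi(g)-U^*\rho(g)U\|_1\le\delta$ for all $g$. Let $\Tt$ act on $PL^2(M_\infty)e$ by $\kappa(\tilde g)X:=\rho(g)X\sigma(\tilde g)^*$. We have
\[
|\langle\kappa(\tilde g)U,U\rangle|=|\tau(U^*\rho(g)U\phi(g)^*)|\ge1-\delta .
\]
So the norm-closed convex hull of the orbit of $U\otimes\overline U$ under $\kappa\otimes\overline\kappa$ does not contain $0$. Its element of least norm is a non-zero positive Hilbert--Schmidt operator that commutes with $\kappa$. An eigenspace for a non-zero eigenvalue is a finite-dimensional representation of $\Tt$ on which $\zeta$ acts as $\exp(-2\pi i\beta)\ne1$. This contradicts Lemma~\ref{lem:map}.
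\end{proof}

\begin{remark}
The change of dimension in Theorem~\ref{thm:tracial} cannot be avoided in general. It is necessary for every amenable group that generates a $\mathrm{II}_1$ factor \cite[Section 1.2]{DOT}, for example for $(\Z/2\Z)\wr\Z$.
\end{remark}

\section{Finite dimensions and approximation properties}\label{s:approx}

\begin{proof}[Proof of Theorem~\ref{thm:fd}]
For $F,F'$ and $V$, take the corrections from Section~\ref{ss:FV}. The projection $P$ has finite rank, by Proposition~\ref{prop:cut}. For $F'$ and $V$, Lemma~\ref{lem:map} shows that $\rho$ is trivial. So $\dist(\phi,1)$ is at most $78\eps$ and $598\eps$, respectively. By the same lemma, every element of $T$ is a product of three elements of copies of $F'$. So for $T$ we get $\dist(\phi,1)\le(3\cdot78+2)\eps$.

For $F$, put $\delta=65\eps$. The representation $\rho$ is trivial on $F'$, so it is a sum of characters. If $\operatorname{rank}P\le n$, add a trivial summand to obtain a representation $\rho'$ on a projection $P'\ge P$ of rank $n$. Otherwise, let $\rho'$ be the restriction of $\rho$ to an invariant projection $P'\le P$ of rank $n$. In the second case $\operatorname{rank}(P-P')\le\operatorname{rank}(P-UU^*)$, so $\|P-P'\|\le\delta$. In both cases $X:=P'U$ is a contraction between $n$-dimensional spaces, with
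\[
\|e-X^*X\|\le2\delta,\qquad\dist(\phi,X^*\rho'(\cdot)X)\le2\delta .
\]
Write $X=Q|X|$ with $Q$ a unitary between these spaces. Then $\|Q-X\|\le2\delta$, so the representation $Q^*\rho'(\cdot)Q$ is within $6\delta=390\eps$ of $\phi$.

Finally, let $G\ne F$, let the norm be submultiplicative, and put $d:=\dist(\phi,1)\le600\eps$. The identity
\[
2(\phi(g)-1)=(\phi(g)^2-1)-(\phi(g)-1)^2
\]
gives $2d\le d+\eps+d^2$, which is the claimed bound. A constant map $g\mapsto u$ has defect $\|u-1\|$, and this is also its distance from the trivial representation, the only one there is. So the coefficient $1$ is optimal.
\end{proof}

Following \cite{FFR}, a group $G$ is \emph{uniformly $\Uf$-approximable} if there are maps $\phi_k$ from $G$ to groups in $\Uf$ with $\defe(\phi_k)\to0$ and $\liminf_k\|\phi_k(g)-1\|>0$ for all $g\neq1$. Each of the four Thompson groups contains $F'$, on which $\phi_k$ is within $600\defe(\phi_k)$ of the trivial map. We conclude:

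\begin{corollary}\label{cor:approx}
Let $\Uf$ be a family of finite-dimensional unitary groups with arbitrary unitarily invariant norms, for example the normalized Hilbert--Schmidt norms. Then $F,F',T$ and $V$ are uniformly $\Uf$-stable with a linear estimate, and none of them is uniformly $\Uf$-approximable.
\end{corollary}

\end{document}
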